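\documentclass[12pt,reqno]{amsproc}
\usepackage[margin=.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathpazo,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
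\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\corr}{corr}

\begin{document}

\title[Lyapunov Equations along Quiver Representations]{Lyapunov Equations along Quiver Representations\\ in Almost Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The covariance of data transported along all walks of a quiver representation solves a generalised Lyapunov equation $X-\sum_e A_eXA_e^*=Y$. We show that every stable equation of this form, with $k$ terms, matrices of size $n$ and condition bound $\kappa$, can be solved to accuracy $\epsilon$ in $k\,n^{\omega}(n\kappa)^{o(1)}\log(1/\epsilon)$ arithmetic operations. Here $\omega$ is the exponent of matrix multiplication, and no symmetry, sparsity or low rank is assumed. The same bound follows for Gramians of stochastic linear systems and for steady states of quantum channels. The main step is an algorithm that learns a fast approximation of a completely positive map from $n^{o(1)}$ of its values.
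\end{abstract}

\maketitle

\section*{Introduction}

A {\bf walk} in a quiver $Q$ is a finite sequence of composable edges, with repetitions allowed. A representation $\bA_\bullet$ of $Q$ attaches a linear map $\bA_p$ to each walk $p$, so data observed at one vertex can be carried to every vertex downstream. Adding up the covariances of all the transported data produces the solution $X$ of
\begin{equation}\label{eq:main}
X-\Phi(X)=Y, \qquad\text{where}\qquad \Phi(X)=\sum_{e}\bA_eX\bA_e^*.
\end{equation}
Here the edge maps are viewed as $n\times n$ matrices acting on the total space, and $Y$ records the covariances at the vertices. Maps of the form $\Phi$ are called {\bf completely positive}, and \eqref{eq:main} is a {\bf generalised Lyapunov equation}. It is {\em stable} if $\Phi$ has spectral radius less than one. This equation is a computational bottleneck in at least three subjects.

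\begin{enumerate}
\item {\bf Data on quivers:} Seigal, Harrington and Nanda \cite{SHN} defined principal components constrained to the space of sections of a representation. They observed that these do not approximate the representation itself, that a generic representation of a strongly connected quiver has no nonzero sections, and that cycles complicate the task of fitting maps to data along paths. Summing over walks gives principal components and fitting objectives that remain meaningful in the presence of cycles, provided that one can solve \eqref{eq:main}.
\item {\bf Model reduction:} The principal components of a linear system are read from its Gramians \cite{Moore}. For bilinear systems, stochastic systems and weighted automata, the Gramians solve \eqref{eq:main} or its continuous-time analogue \cite{BD,BPP}.
\item {\bf Open quantum systems:} Steady states of quantum channels and of Lindblad equations solve the limiting case of \eqref{eq:main} in which the spectral radius is one \cite{BGRT}.
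\end{enumerate}

\noindent When $\Phi$ has a single term, the equation is solved by triangularising one matrix, or by squaring it repeatedly. Both methods fail with two terms. A pair of matrices has no common triangular form, and each squaring of $\Phi$ squares the number of terms.

\subsection*{This Paper}
Fix $\omega\in(2,3]$ such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ arithmetic operations. We call linear maps between spaces of matrices {\em operators}, and give them the norm induced by the Frobenius norm. Our main result says that a polynomially conditioned stable equation costs almost the same to solve as its left side costs to evaluate.

\begin{theorem*}[A]
Fix $\delta>0$. Let $\Phi$ be a completely positive operator on $n\times n$ matrices, with spectral radius less than one, and let $\kappa\geq 2$ be a known upper bound for $\|\Phi\|$ and $\|(\id-\Phi)^{-1}\|$. Given $Y$ and $0<\epsilon<1/2$, a randomised algorithm returns, with probability at least $0.99$, a matrix $X$ with
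\[
\|X-(\id-\Phi)^{-1}Y\|_F\leq\epsilon\|Y\|_F .
\]
It uses $O\big((n\kappa)^\delta\log(1/\epsilon)\big)$ evaluations of $\Phi$ and $\Phi^*$, and $O\big(n^\omega(n\kappa)^\delta\log(1/\epsilon)\big)$ further arithmetic operations.
\end{theorem*}

For a fixed quiver and $\kappa\leq n^{O(1)}$, the total cost is $n^{\omega+o(1)}\log(1/\epsilon)$. The exponent cannot be lowered without speeding up approximate matrix multiplication, since for a single edge between two vertices the solution is $Y+\bA_eY\bA_e^*$.

The algorithm never looks at the matrices $\bA_e$. It passes through a sequence of resolvents of $\Phi$, and uses a slow solver for each resolvent to {\em learn} a fast approximation of it. Our second result makes this possible.

\begin{theorem*}[B]
Fix $\delta>0$. Let $R$ be a completely positive operator on $n\times n$ matrices. Suppose $R(D)\preceq D$ and $R^*(D)\preceq D$ for a known positive diagonal matrix $D$ of condition number at most $\kappa$. For $0<\epsilon<1/2$, put
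\[
M=n^\delta\big(\epsilon^{-1}\log(n\kappa/\epsilon)\big)^{c},
\]
where $c$ is an absolute constant. Using $O(M)$ evaluations of $R$ and $R^*$, and $O(Mn^\omega)$ further operations, a randomised algorithm constructs an operator $\widetilde R$ that satisfies $\|R-\widetilde R\|\leq\epsilon$ with probability at least $0.99$. Both $\widetilde R$ and its adjoint can be applied in $O(Mn^\omega)$ operations.
\end{theorem*}

The proof builds $\widetilde R$ greedily from terms $X\mapsto GXH^*$. Random matrices that witness the current error are used to find the next term. A few witnesses are enough only if their mass is spread over many rows and columns, so subspaces on which they concentrate are set aside and treated recursively. This leaves very tall blocks, whose left factors cannot be determined from a few queries to the block. Here complete positivity is essential: it guarantees that those factors have already been found while learning a square block.

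\subsection*{Related Work}
Viewed as a linear system in $n^2$ unknowns, \eqref{eq:main} can be solved by elimination in $O(n^{2\omega})$ operations. For a bounded number of terms, Krylov methods terminate in $O(n^{\omega+2})$ operations in exact arithmetic, and their convergence bounds give $n^\omega$ times a power of the condition number. There are many effective methods for equations with further structure, such as terms or solutions of low rank; see \cite{Damm,Sim} and the recent accounts in \cite{PIS,BGRT}. Preconditioners with few Kronecker terms are studied in \cite{Voet}. We are not aware of a published bound close to $n^\omega$ for general stable equations of polynomial condition number.

Theorem (A) is a matrix counterpart of the fast solvers for graph Laplacians \cite{ST} and Markov chains \cite{CKP}. Solvers for connection Laplacians \cite{KLPSS} treat the vertex dimensions as constants, whereas these dimensions are the whole difficulty here. Our outer loop, which decreases a shift while recomputing scalings, follows the treatment of nonnegative matrices in \cite{AJSS}. Learning preconditioners from matrix-vector products along such a homotopy appears in \cite{JLMSST}, for a dictionary of positive semidefinite matrices that is known in advance.

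That a known channel can be approximated by sampling a smaller number of terms is due to Lancien and Winter \cite{LW}, in different norms. Our greedy step is the Frank--Wolfe method \cite{FW}, used as in weak regularity lemmas \cite{FK}. Finding the next term is an instance of the noncommutative Grothendieck problem. Naor, Regev and Vidick \cite{NRV} approximate that problem by semidefinite programming, and deduce a decomposition of explicitly given operators. We need a much cheaper spectral substitute. The argument for tall blocks adapts Haagerup's Cauchy--Schwarz inequality for tensor products; see \cite{Pis}.

\subsection*{Organisation}
In \S\ref{sec:cp} we fix conventions and record the tools we need. Witnesses are introduced in \S\ref{sec:wit}, and \S\ref{sec:atoms} shows how to extract a useful term from them. The greedy algorithm is analysed in \S\ref{sec:greedy}, and two reductions in \S\ref{sec:red} complete the proof of Theorem (B). Theorem (A) is proved in \S\ref{sec:solve}. We return to quivers and principal components in \S\ref{sec:pc}.

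\section{Completely Positive Maps and Black Boxes}\label{sec:cp}

All matrices are complex. We write $\ip{Y,X}=\tr(Y^*X)$, and $\|X\|$ for the spectral norm. Given two families $A=(A_j)$ and $B=(B_j)$ of matrices with the same finite index set, put
\[
T_{A,B}(X)=\sum_jA_jXB_j^*.
\]
The completely positive operators are those of the form $T_{A,A}$. They preserve the order $\preceq$, and are closed under sums, compositions, adjoints and limits \cite{Choi}. Products such as $\Pi A\Pi$ are formed term by term.

\begin{definition}
A family $A$ is {\bf contractive} if $\sum_jA_jA_j^*\preceq I$ and $\sum_jA_j^*A_j\preceq I$. It has {\em size} $a$ if its members are $a\times a$. An {\bf atom} is an operator $X\mapsto GXH^*$ with $\|G\|,\|H\|\leq1$. An {\bf atom sum} of {\em weight} $\Lambda$ is a nonnegative combination of atoms whose coefficients add up to at most $\Lambda$; its {\em length} is the number of atoms.
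\end{definition}

\begin{lemma}\label{lem:cs}
For all families $A,B$ we have
\[
\|T_{A,B}\|^2\leq\Big\|\sum A_jA_j^*\Big\|\,\Big\|\sum B_j^*B_j\Big\|
\quad\text{and}\quad
\|T_{A,B}\|^2\leq\Big\|\sum A_j^*A_j\Big\|\,\Big\|\sum B_jB_j^*\Big\|.
\]
Thus $\|R\|^2\leq\|R(I)\|\,\|R^*(I)\|$ for completely positive $R$. If moreover $R(D)\preceq D$ and $R^*(D)\preceq D$ for some $D\succ0$, then $\|R\|\leq1$.
\end{lemma}
\begin{proof}
Apply Cauchy--Schwarz to the two expressions
\[
\ip{Y,T_{A,B}X}=\sum_j\ip{A_j^*Y,XB_j^*}=\sum_j\ip{YB_j,A_jX}.
\]
For the last claim, $(R^*R)^t(D)\preceq D$ for all $t$, so $(R^*R)^t(I)$ is bounded. Hence the powers of the self-adjoint operator $R^*R$ are bounded, and its norm is at most one.
\end{proof}

\subsection{The model of computation}
We count exact arithmetic operations, including comparisons, square roots and Gaussian samples. Throughout, $\nu$ is a large parameter such that all dimensions and reciprocal tolerances are at most $\nu^{O(1)}$. In Theorem (B) we may take it to be a large multiple of $n\kappa/\epsilon$. Put $\lambda=C\log\nu$ for a large constant $C$. Each probabilistic estimate below fails with probability at most $\nu^{-C'}$, where $C'$ grows with $C$. We make $\nu^{O(1)}$ such estimates, each with fresh samples, and so we assume from now on that all of them hold. The notation $\poly(x)$ stands for a quantity bounded by a constant times a fixed power of $x$; the power is absolute.

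A {\bf black box} for an operator $T$ is a procedure that applies a fixed operator $\cT$ and its adjoint, where $\|\cT-T\|$ is at most a sufficiently small fixed power of $1/\nu$. We will prove Theorem (B) for black boxes in this sense. A {\bf step} is one use of a black box, or $n^\omega\poly(\lambda)$ arithmetic operations.

Products, inverses, Cholesky factors, and projections onto sums and intersections of subspaces each take one step. So does approximate diagonalisation: for Hermitian $H$, one can compute a unitary $U$ and a real diagonal $D$ with $\|H-UDU^*\|\leq\zeta\|H\|$ in $n^\omega\poly(\log(n/\zeta))$ operations. See \cite{Sob}; the nearly unitary matrix produced there is made unitary by orthonormalising it.

\begin{lemma}\label{lem:heavy}
Suppose a matrix $H\succeq0$ is known to within $\tau/4$ in norm. In one step we can find an orthogonal projection $E$ of rank at most $3\tr(H)/\tau$ with $E^\perp HE^\perp\preceq\tau I$, where $E^\perp=I-E$.
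\end{lemma}
\begin{proof}
Compute $UDU^*$ within $\tau/3$ of $H$, and let $E$ project onto its eigenvectors with eigenvalue above $2\tau/3$. Then $E^\perp HE^\perp\preceq\tau I$ and $EHE\succeq(\tau/3)E$.
\end{proof}

\subsection{Sampling}
For a centred Gaussian $a\times b$ matrix $X$, whose entries may be correlated, let
\[
v(X)=\max\big\{\|\E XX^*\|,\|\E X^*X\|\big\}.
\]
By \cite[Theorem 1.5]{Tropp}, the probability that $\|X\|\geq t$ is at most $(a+b)e^{-t^2/2v(X)}$. Applying this also to $X$ reshaped as a column, we may assume that every sample satisfies
\begin{equation}\label{eq:gauss}
\|X\|^2\leq\lambda\,v(X)\qquad\text{and}\qquad\|X\|_F^2\leq\lambda\,\E\|X\|_F^2 .
\end{equation}
The matrix Bernstein inequality \cite[Theorem 1.6]{Tropp} gives the following. If a random scalar, matrix or operator $Z$ has norm at most $r$, then the mean $\widehat Z$ of $m\geq\lambda$ independent copies satisfies
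\begin{equation}\label{eq:bern}
\|\widehat Z-\E Z\|=O\big(r\sqrt{\lambda/m}\big).
\end{equation}
We apply this to quadratic functions of Gaussian matrices, with $r$ supplied by \eqref{eq:gauss}. By the Gaussian tail bound, discarding the event on which \eqref{eq:gauss} fails changes $\E Z$ by at most $r\nu^{-C'}$.

\section{Witnesses}\label{sec:wit}

Let $\Delta$ be a nonzero operator from $\C^{a\times b}$ to itself. We measure it by its Schatten norm $\|\Delta\|_p$, regarding it as a matrix of size $ab$. Fix $p=4q+2\geq6$ of order $\lambda$, large enough that $N^{2/p}\leq2$ for the dimension $N$ of every space of matrices that we meet. Then $\|\Delta\|\leq\|\Delta\|_p\leq2\|\Delta\|$.

\begin{definition}
Let $\Xi$ have independent standard complex Gaussian entries, and put $\Delta_0=\Delta/\|\Delta\|_p$. The {\bf witness} of $\Delta$ is the pair of random matrices
\[
X=(\Delta_0^*\Delta_0)^q\,\Xi,\qquad Y=\Delta_0X.
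\]
The {\bf correlation} of an operator $\cS$ with a random pair $(X,Y)$ is $\corr(\cS)=\re\E\ip{Y,\cS X}$.
\end{definition}

The covariance operators of $X$ and $Y$ are $|\Delta_0|^{p-2}$ and $|\Delta_0^*|^p$. With H\"older's inequality this gives
\[
\E\|X\|_F^2\leq2,\qquad\E\|Y\|_F^2=1,\qquad\corr(\Delta)=\|\Delta\|_p .
\]
A sample costs $O(\lambda)$ applications of $\Delta$ and $\Delta^*$. The normalising constant $\|\Delta\|_p^p$ is the mean of $\|\Delta(\Delta^*\Delta)^q\Xi\|_F^2$, so by \eqref{eq:bern} it can be estimated to relative accuracy $\zeta$ from $\poly(\lambda/\zeta)$ samples. We take $\zeta$ well below the other relative tolerances in use, and count its effect as part of the sampling error.

The functional $\corr(\cE)=\re\tr(|\Delta_0|^{p-2}\Delta_0^*\cE)$ is the derivative of $\|\cdot\|_p$ at $\Delta$. The Ball--Carlen--Lieb inequality \cite{BCL} states that
\[
\|\Delta+\cE\|_p^2+\|\Delta-\cE\|_p^2\leq2\|\Delta\|_p^2+2(p-1)\|\cE\|_p^2.
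\]
Bounding $\|\Delta-\cE\|_p^2$ from below by convexity, we obtain
\begin{equation}\label{eq:smooth}
\|\Delta+\cE\|_p^2\leq\|\Delta\|_p^2+2\|\Delta\|_p\corr(\cE)+2p\|\cE\|_p^2 .
\end{equation}

A {\bf compression} is an operator $\bP(Z)=\Pi Z\Pi'$, where $\Pi$ and $\Pi'$ are orthogonal projections. Its {\em corank} is the larger of the ranks of $\Pi^\perp$ and $\Pi'^\perp$. Its range is again a space of matrices. When we compress repeatedly, each compression is chosen inside the range of the previous one, so the coranks add at worst.

The next lemma says that either a small compression noticeably shrinks $\Delta$, or most of the witness is spread out.

\begin{lemma}\label{lem:dich}
Let $\tau>0$ and $0<\gamma<1$. Using $\poly(\lambda/\gamma)$ steps and samples of the witness $(X,Y)$ of $\Delta$, we can find a compression $\bP$ of corank $O(1/\tau)$, and identify one of the following statements that holds.
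\begin{enumerate}
\item We have $\|\bP\Delta\bP\|_p^p\leq(1-\gamma^2/4)\|\Delta\|_p^p$.
\item We have $v(\bP X),v(\bP Y)\leq\tau$, and $|\corr(\cS)-\corr(\bP\cS\bP)|\leq5\sqrt\gamma\,\|\cS\|$ for every operator $\cS$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $\bP=\id$ and $w=2$, so that $v(\bP X),v(\bP Y)\leq w$. While $w>\tau$, proceed as follows. For $Z=\bP X$ and $Z=\bP Y$, estimate $\E ZZ^*$ and $\E Z^*Z$ to within $w/8$. By \eqref{eq:gauss} and \eqref{eq:bern} this takes $\poly(\lambda)$ samples. Each of these four matrices has trace at most $2$. Apply Lemma \ref{lem:heavy} to each with threshold $w/2$, and remove the resulting subspaces, of dimension at most $12/w$, on the corresponding side. Compressing on the opposite side only decreases a second moment, so we may now replace $w$ by $w/2$. This loop ends after $O(\lambda)$ rounds, with total corank $O(1/\tau)$.

Now let $m_X=\E\|X-\bP X\|_F^2$ and $m_Y=\E\|Y-\bP Y\|_F^2$, and estimate $m_X+m_Y$ to within $\gamma$. If the estimate is below $3\gamma$, then $m_X,m_Y\leq4\gamma$. By Cauchy--Schwarz the two correlations in (2) differ by at most $(\sqrt{2m_Y}+\sqrt{m_X})\|\cS\|$, so (2) holds.

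Otherwise $m_X\geq\gamma$ or $m_Y\geq\gamma$. Jensen's trace inequality gives
\[
\|\bP\Delta_0\bP\|_p^p\leq\tr\big((\bP|\Delta_0|^2\bP)^{p/2}\big)\leq1-x,\qquad\text{where }x=\tr\big((\id-\bP)|\Delta_0|^p\big).
\]
The same argument for $\Delta_0^*$ gives $\|\bP\Delta_0\bP\|_p^p\leq1-m_Y$. Finally, H\"older's inequality shows that
\[
m_X=\tr\big((\id-\bP)|\Delta_0|^{p-2}\big)\leq2x^{1-2/p}\leq2\sqrt x .
\]
So $x\geq\gamma^2/4$ or $m_Y\geq\gamma$, and (1) follows in either case.
\end{proof}

\section{Finding Correlated Atoms}\label{sec:atoms}

In this section $A$ and $B$ are contractive families of sizes $a\geq b$. The algorithms are not given these families.

\begin{definition}
For $h\geq1$, a jointly Gaussian centred pair $(X,Y)$ of $a\times b$ matrices is {\bf $h$-flat} if $\E\|X\|_F^2\leq2$, $\E\|Y\|_F^2\leq1$ and $v(X),v(Y)\leq h/b$.
\end{definition}

Suppose that we can sample an $h$-flat pair satisfying
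\begin{equation}\label{eq:promise}
\corr(T_{A,B})\geq\epsilon/2 .
\end{equation}
We seek a single atom whose correlation is not much smaller. Define an operator from $\C^{a\times a}$ to $\C^{b\times b}$ by
\[
F(G)=\E\,Y^*GX.
\]
The atom $Z\mapsto GZH^*$ has correlation $\re\ip{H,F(G)}$, and therefore $\corr(T_{A,B})=\re\sum_j\ip{B_j,F(A_j)}$. By \eqref{eq:gauss}, every sample satisfies
\begin{equation}\label{eq:size}
\|X\|\,\|Y\|\leq\lambda h/b .
\end{equation}

\subsection{Square blocks}
When $a=b$, a few samples determine $F$ in norm. Its leading singular vectors are not yet enough, because an atom requires control of the spectral norms of $G$ and $H$. We obtain this control from Lemma \ref{lem:dich}.

\begin{proposition}\label{prop:square}
If $a=b$ and \eqref{eq:promise} holds, then $\poly(\lambda h/\epsilon)$ steps and samples suffice to find an atom with correlation at least $1/\poly(\lambda h/\epsilon)$.
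\end{proposition}
\begin{proof}
By \eqref{eq:size}, each sampled operator $G\mapsto aY^*GX$ has norm at most $\lambda h$. By \eqref{eq:bern}, the mean $\Psi$ of $\poly(\lambda h/\epsilon)$ such operators satisfies
\[
\|\Psi\|\leq\lambda h\qquad\text{and}\qquad\|\Psi-aF\|\leq\epsilon/(100\lambda).
\]
In particular $\|aF\|\leq2\lambda h$.

We first check that no small compression destroys $\Psi$. Put $\rho=(\epsilon/32\lambda h)^2$, and let $\bQ$ be a compression of corank at most $\rho a$. Contractivity gives $\sum\|A_j\|_F^2\leq a$ and $\sum\|A_j-\bQ A_j\|_F^2\leq2\rho a$, and likewise for $B$. Hence
\[
a\|\bQ F\bQ\|\geq\re\sum_j\ip{\bQ B_j,F(\bQ A_j)}\geq\frac\epsilon2-2\sqrt{2\rho}\,\|aF\|\geq\frac\epsilon4 ,
\]
and so $\|\bQ\Psi\bQ\|_p\geq\epsilon/5$.

Apply Lemma \ref{lem:dich} to $\Psi$ with $\gamma=(\epsilon/50\lambda h)^2$ and a threshold $\tau$ to be chosen. Whenever outcome (1) occurs, pass to the compressed operator and repeat. Initially $\|\Psi\|_p\leq2\lambda h$, so there is a number $N=\poly(\lambda h/\epsilon)$, independent of $\tau$, such that $N$ occurrences of outcome (1) would bring this norm below $\epsilon/5$. Choose $\tau=\poly(\lambda h/\epsilon)/a$ so that $N$ compressions of corank $O(1/\tau)$ have total corank at most $\rho a$. By the preceding paragraph, outcome (2) must occur within $N$ rounds.

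At that point the current operator has correlation at least $\epsilon/5$ with its own witness. The compressed witness is therefore a Gaussian pair $(G,H)$ with $v(G),v(H)\leq\tau$ and
\[
\re\E\ip{H,\Psi G}\geq\epsilon/5-5\sqrt\gamma\,\lambda h=\epsilon/10 .
\]
Draw $\poly(\lambda h/\epsilon)$ samples of this pair, and keep the one that maximises $\re\ip{H,\Psi G}$. By \eqref{eq:bern} the maximum is at least $\epsilon/20$. By \eqref{eq:gauss} we have $\|G\|_F\|H\|_F\leq2\lambda$, so
\[
a\re\ip{H,F(G)}\geq\epsilon/20-\epsilon/50>\epsilon/40 .
\]
Also $\|G\|^2,\|H\|^2\leq\lambda\tau$. Dividing both matrices by $\sqrt{\lambda\tau}$ gives an atom with correlation at least $\epsilon/(40\lambda a\tau)$.
\end{proof}

\subsection{Tall blocks}
When $a$ is much larger than $b$, a few samples no longer determine $F$, although they do determine $F(G)$ for any fixed $G$. We therefore need a short list of candidates for $G$. Any good approximation of the square block $T_{A,A}$ supplies one.

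\begin{proposition}\label{prop:tall}
Assume \eqref{eq:promise}, and suppose we are given an atom sum $\cS_0$ of length $L$ and weight $\Lambda_0\geq1$ with $\|T_{A,A}-\cS_0\|\leq\epsilon^2/16$. Then $\poly(\lambda hL\Lambda_0/\epsilon)$ steps and samples suffice to find an atom with correlation at least $1/\poly(\lambda h\Lambda_0/\epsilon)$.
\end{proposition}
\begin{proof}
Write $\cS_0(Z)=\sum_lc_lG_lZH_l^*$, and put $\eta=\epsilon^2/(12\Lambda_0\sqrt b)$. We claim that
\begin{equation}\label{eq:claim}
\max_l\|F(G_l)\|_F\geq\eta .
\end{equation}

Let $\mathcal H$ be the Hilbert space of square integrable random variables, and regard $X$ and $Y$ as linear maps $\C^b\to\C^a\otimes\mathcal H$. Take polar decompositions $X=U\alpha$ and $Y=V\beta$. Here $U,V$ are partial isometries, while $\alpha=(\E X^*X)^{1/2}$ and $\beta=(\E Y^*Y)^{1/2}$ satisfy $\|\alpha\|_F\leq\sqrt2$ and $\|\beta\|_F\leq1$. Then
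\[
F(G)=\beta f(G)\alpha,\qquad\text{where }f(G)=V^*(G\otimes I)U.
\]
The sesquilinear form $\phi(Z,W)=\tr(\beta Z\alpha W^*)$ on $b\times b$ matrices is positive semidefinite, and $\ip{B_j,F(A_j)}=\phi(f(A_j),B_j)$. So \eqref{eq:promise} and Cauchy--Schwarz give
\begin{equation}\label{eq:haag}
\frac{\epsilon^2}4\leq\sum_j\phi(B_j,B_j)\cdot\sum_j\phi\big(f(A_j),f(A_j)\big).
\end{equation}
The first factor is $\ip{\beta,T_{B,B}\alpha}\leq\sqrt2$, by Lemma \ref{lem:cs}. For the second, define a linear functional on operators $\cS$ of $\C^{a\times a}$ by
\[
\ell(\cS)=\big\langle V\beta V^*,\,(\cS\otimes\id)(U\alpha U^*)\big\rangle .
\]
The Hilbert--Schmidt maps of $\C^a\otimes\mathcal H$ form the Hilbert space tensor product of those of $\C^a$ and those of $\mathcal H$. Hence $\|\cS\otimes\id\|=\|\cS\|$ and $|\ell(\cS)|\leq\sqrt2\|\cS\|$. On the operator $Z\mapsto GZH^*$, the functional $\ell$ takes the value
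\[
\phi\big(f(G),f(H)\big)=\tr\big(F(G)f(H)^*\big).
\]
Thus the second factor in \eqref{eq:haag} is $\ell(T_{A,A})$. Moreover $\|f(H_l)\|\leq1$, so the value of $\ell$ on the $l$-th atom of $\cS_0$ has modulus at most $\sqrt b\,\|F(G_l)\|_F$. Writing $T_{A,A}=(T_{A,A}-\cS_0)+\cS_0$, we find
\[
\frac{\epsilon^2}4\leq\sqrt2\Big(\sqrt2\cdot\frac{\epsilon^2}{16}+\Lambda_0\sqrt b\,\max_l\|F(G_l)\|_F\Big),
\]
which implies \eqref{eq:claim}.

Let $\widehat F_l$ be a sample mean of $Y^*G_lX$. By \eqref{eq:size} it has norm at most $\lambda h/b$. By \eqref{eq:bern}, taking $\poly(\lambda h\Lambda_0/\epsilon)$ samples brings it within $\eta/(4\sqrt b)$ of $F(G_l)$ in norm, and so within $\eta/4$ in Frobenius norm. Choose $l$ to maximise $\|\widehat F_l\|_F$, which is then at least $3\eta/4$. The matrices $G=G_l$ and $H=b\widehat F_l/(\lambda h)$ define an atom with correlation at least
\[
\frac b{\lambda h}\cdot\frac{3\eta}4\cdot\frac\eta2=\frac{\epsilon^4}{384\,\lambda h\Lambda_0^2}.\qedhere
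\]
\end{proof}

\section{The Greedy Approximation}\label{sec:greedy}

We can now learn $T_{A,B}$ away from subspaces of small relative dimension.

\begin{proposition}\label{prop:greedy}
Let $A,B$ be contractive families of sizes $a\geq b$, and suppose we have black boxes for $T_{A,A}$ and $T_{A,B}$. For $0<\epsilon,\theta<1$, we can find in $\poly(\lambda/\epsilon\theta)$ steps orthogonal projections $\Pi,\Pi'$ of coranks at most $\theta a$ and $\theta b$, and an atom sum $\cS$ of length and weight $\poly(\lambda/\epsilon\theta)$, such that
\[
\|T_{\Pi A\Pi,\,\Pi'B\Pi'}-\cS\|\leq3\epsilon .
\]
\end{proposition}
\begin{proof}
We first describe a loop that relies on an {\em atom finder}. This is a procedure which, for some $\Lambda\geq1$ depending on $h$, takes an $h$-flat pair satisfying \eqref{eq:promise} and returns an atom with correlation at least $2/\Lambda$. Let $\cT$ be the black box for $T_{A,B}$, and put
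\[
\gamma=(\epsilon/200)^2,\qquad\tau=h/b,\qquad s=\epsilon^2/(500p\Lambda^2),
\]
with $h$ to be chosen below. We maintain a compression $\bP$ and an atom sum $\cS$ of weight $\Lambda$, starting from $\bP=\id$ and $\cS=0$. Regard $\Delta=\bP(\cT-\cS)\bP$ as an operator on the range of $\bP$, and repeat the following.

\begin{enumerate}
\item[(a)] Estimate $\|\Delta\|_p$. Stop if the estimate is below $3\epsilon/2$, in which case $\|\Delta\|_p\leq2\epsilon$. Otherwise $\|\Delta\|_p\geq\epsilon$.
\item[(b)] Apply Lemma \ref{lem:dich} to $\Delta$, obtaining a further compression $\bQ$. In outcome (1), replace $\bP$ by $\bQ$ and return to (a).
\item[(c)] In outcome (2), leave $\bP$ unchanged, and estimate $\corr(\bQ\cT\bQ)$ to within $\epsilon/100$, using the witness $(X,Y)$ of $\Delta$. If the estimate is below $0.55\epsilon$, put $\cA=0$. Otherwise the pair $(\bQ X,\bQ Y)$, viewed in $\C^{a\times b}$, is $h$-flat and satisfies \eqref{eq:promise}. Give it to the atom finder, obtain an atom $\cA'$, and put $\cA=\bQ\cA'\bQ$, which is again an atom.
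\item[(d)] Replace $\cS$ by $(1-s)\cS+s\Lambda\cA$.
\end{enumerate}

We show by induction that $\|\Delta\|_p$ never increases, so that it is always at most $3$. This is clear in (b). If $\cA=0$ in (c), then Lemma \ref{lem:dich} gives $\corr(\cT)\leq0.56\epsilon+5\sqrt\gamma\|\cT\|\leq0.6\epsilon$. In the other case $\Lambda\corr(\cA)\geq2\geq\corr(\cT)$. Either way, (d) adds $s\cE$ to $\Delta$, where $\cE=\bP(\cT-\Lambda\cA)\bP-\Delta$ satisfies
\[
\corr(\cE)\leq0.6\epsilon-\|\Delta\|_p\leq-0.4\|\Delta\|_p\qquad\text{and}\qquad\|\cE\|_p\leq8\Lambda .
\]
By \eqref{eq:smooth} and the choice of $s$,
\[
\|\Delta+s\cE\|_p^2\leq(1-0.8s)\|\Delta\|_p^2+128ps^2\Lambda^2\leq(1-s/2)\|\Delta\|_p^2 .
\]

It follows that outcome (1) occurs $O(p\gamma^{-2}\log(3/\epsilon))$ times. This bound does not involve $h$ or $\Lambda$. Each occurrence adds $O(b/h)$ to the corank of $\bP$, so we may fix $h=\poly(\lambda/\epsilon\theta)$ to keep the total below $\theta b$. This determines $\Lambda$ and $s$, and (d) is executed $O(s^{-1}\log(3/\epsilon))$ times. On stopping, the atom sum $\bP\cS\bP$ is within $3\epsilon$ of $\bP T_{A,B}\bP$.

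To prove the proposition we run the loop twice. The first run is on the pair $(A,A)$, with parameters $\epsilon^2/48$ and $\theta/4$, and with Proposition \ref{prop:square} as the atom finder. Let $\Pi_0$ project onto the intersection of the ranges of the two resulting projections. Its corank is at most $\theta a/2$. Put $A'=\Pi_0A\Pi_0$. Compressing the output by $\Pi_0$ gives an atom sum $\cS_0$, of length and weight $\poly(\lambda/\epsilon\theta)$, with $\|T_{A',A'}-\cS_0\|\leq\epsilon^2/16$. The second run is on the pair $(A',B)$, regarding $A'$ as a family on the range of $\Pi_0$ padded with zeros, and starting from the compression $Z\mapsto\Pi_0Z$. It uses parameters $\epsilon$ and $\theta/2$, with Proposition \ref{prop:tall} as the atom finder. Its output has the required properties.
\end{proof}

\section{Learning Completely Positive Maps}\label{sec:red}

Two tasks remain before we reach Theorem (B). We must account for the subspaces that were set aside, and for the matrix $D$.

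\subsection{The exceptional subspaces}

\begin{theorem}\label{thm:unital}
Theorem {\rm (B)} holds when $D=I$.
\end{theorem}
\begin{proof}
Write $R=T_{K,K}$, where $K$ is contractive. Call $V^*KV$ a {\em corner} of $K$ if $V$ is a known isometry into $\C^n$. Corners are contractive, and a black box for $R$ gives one for $T_{A,B}$ whenever $A$ and $B$ are corners. We approximate $T_{A,B}$ by recursion on the sizes $a$ and $b$, with a tolerance $\epsilon_0$ to be chosen. There is nothing to do if either size is zero. Since $T_{A,B}(X)=T_{B,A}(X^*)^*$, we may assume $a\geq b$.

Apply Proposition \ref{prop:greedy} with parameters $\epsilon_0$ and $\theta=\epsilon_0^2/(14n^\delta)$, obtaining projections $\Pi$ and $\Pi'$. The matrix
\[
H=T_{A,A}(\Pi^\perp)+T_{A,A}^*(\Pi^\perp)
\]
has trace at most $2\theta a$. Apply Lemma \ref{lem:heavy} to it with threshold $\epsilon_0^2$, and enlarge the resulting subspace by the range of $\Pi^\perp$. This gives a projection $E\succeq\Pi^\perp$ with $E^\perp HE^\perp\preceq\epsilon_0^2I$, whose rank is at most $7\theta a/\epsilon_0^2=a/(2n^\delta)$. With $A'=EAE$, we have
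\[
A=\Pi A\Pi+A'-\Pi A'\Pi+E^\perp A\Pi^\perp+\Pi^\perp AE^\perp .
\]
By Lemma \ref{lem:cs} and the bound on $E^\perp HE^\perp$, each of the last two families contributes an operator of norm at most $\epsilon_0$ when paired with a contractive family. Decompose $B$ in the same way, obtaining $B'$. Then $T_{A,B}$ is within $4\epsilon_0$ of
\[
T_{\Pi A\Pi,\,\Pi'B\Pi'}+\big(T_{A',B}-T_{\Pi A'\Pi,\,B}\big)+\big(T_{\Pi A\Pi,\,B'}-T_{\Pi A\Pi,\,\Pi'B'\Pi'}\big).
\]
We have approximated the first term to within $3\epsilon_0$. The other four are obtained from $T_{A',B}$ and $T_{A,B'}$ by compressing. Restricted to the ranges of their projections, $A'$ and $B'$ are corners of sizes at most $a/(2n^\delta)$ and $b/(2n^\delta)$. So two recursive calls complete the approximation, with error at most $7\epsilon_0$ plus four times the larger of their errors.

The recursion has depth at most $d=2\lceil1/\delta\rceil$. It makes $O(2^d)$ calls in total, and has error $O(4^d\epsilon_0)$. We may therefore take $\epsilon_0$ to be $\epsilon$ times a constant depending on $\delta$. The number of steps, and the number of matrix products needed to apply the result, are $\poly(n^\delta\lambda/\epsilon)$. Dividing $\delta$ by an absolute constant gives the stated bounds.
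\end{proof}

\subsection{Unequal weights}
For general $D$, a short atom sum need not exist: the operator $R$ might contain a normalised partial trace from a large subspace to a small one. We handle such a block by enlarging its output.

\begin{proof}[Proof of Theorem {\rm (B)}]
Write $R=T_{K,K}$. Let $P_u$ project onto the coordinates where $D$ lies in $[2^u,2^{u+1})$; only $O(\lambda)$ of these projections are nonzero. Assign to the family $A=P_wKP_u$ the {\em ratio} $\mu=2^{w-u}$. The hypotheses on $D$ give
\[
\sum_jA_jA_j^*\preceq2\mu I\qquad\text{and}\qquad\sum_jA_j^*A_j\preceq(2/\mu)I .
\]
Now $R$ is a sum of $O(\lambda^4)$ operators $T_{A,B}$, with $A$ and $B$ of this form. It suffices to approximate each one to within $3\epsilon_0$, where $\epsilon_0$ is a small multiple of $\epsilon/\lambda^4$.

Let $\mu$ and $\mu'$ be the ratios of $A$ and $B$. If they differ by a factor of more than $\epsilon_0^{-2}$, then $\|T_{A,B}\|\leq2\epsilon_0$ by Lemma \ref{lem:cs}, and we discard this term. Otherwise put $\xi=2\epsilon_0^{-2}$. The family $N=A\oplus B$, of size $2n$, satisfies
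\[
\sum_jN_jN_j^*\preceq\xi\mu I\qquad\text{and}\qquad\sum_jN_j^*N_j\preceq(\xi/\mu)I .
\]
We have a black box for $T_{N,N}$, which contains $T_{A,B}$ as a block. Passing to the adjoint if necessary, assume $\mu\geq1$, so that $\mu$ is an integer.

The matrix $T_{N,N}(I)$ has trace at most $2n\xi/\mu$. Lemma \ref{lem:heavy}, with threshold $\epsilon_0^2\mu/\xi$, gives a projection $E$ of rank
\[
r\leq\frac{6n\xi^2}{\epsilon_0^2\mu^2},
\]
and Lemma \ref{lem:cs} shows that $\|T_{N,N}-T_{EN,EN}\|\leq2\epsilon_0$. If $r=0$ we are done. If not, regard each $EN_j$ as a matrix with $r$ rows, let $(e_i)$ be the standard basis of $\C^{\mu^2}$, and consider the family
\[
(\xi\mu)^{-1/2}\,EN_j\otimes e_i,
\]
indexed by pairs $(j,i)$. This family is contractive. Its members have $r\mu^2\leq n\poly(1/\epsilon_0)$ rows, and we pad them with zeros to make them square. Its completely positive operator is $\xi^{-1}\iota\circ T_{EN,EN}$, where $\iota(Z)=Z\otimes I_{\mu^2}/\mu$ is an isometry for the Frobenius norm. So we have a black box for this operator, and Theorem \ref{thm:unital} approximates it to within $\epsilon_0/\xi$. Composing the result with $\xi\iota^*$, which is a multiple of a partial trace, approximates $T_{EN,EN}$ to within $\epsilon_0$. All costs have grown by a factor of $\poly(\lambda/\epsilon)$.
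\end{proof}

\section{Solving the Lyapunov Equation}\label{sec:solve}

We now prove Theorem (A). Let $\nu=n\kappa$, which we may assume to be large. For $\eta\geq0$, consider the resolvent
\[
S_\eta=\big((1+\eta)\id-\Phi\big)^{-1}=\sum_{t\geq0}(1+\eta)^{-t-1}\Phi^t .
\]
It is completely positive, and for $0\leq\eta'<\eta$ it satisfies
\begin{equation}\label{eq:res}
\big(\id-(\eta-\eta')S_\eta\big)S_{\eta'}=S_\eta .
\end{equation}

\begin{lemma}\label{lem:res}
The matrices $S_\eta(I)$ and $S_\eta^*(I)$ lie between $(1+\eta)^{-1}I$ and $\nu I$. Moreover, $\|S_\eta\|\leq\nu$ and $\|(\eta S_\eta)^t\|\leq\nu$ for all $t\geq0$.
\end{lemma}
\begin{proof}
Put $W=S_0(I)$, so that $I\preceq W\preceq\nu I$. The series gives $(1+\eta)^{-1}I\preceq S_\eta(I)\preceq W$. Applying \eqref{eq:res} to $I$, with $\eta'=0$, gives $\eta S_\eta(W)\preceq W$. Hence $(\eta S_\eta)^t(I)\preceq W$. The same arguments apply to $\Phi^*$, and the norm bounds follow from Lemma \ref{lem:cs}.
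\end{proof}

A {\bf solver} for $\eta$ of {\em cost} $m$ is a procedure which, for each constant $C_0$, applies a fixed operator within $\nu^{-C_0}$ of $S_\eta$ in $O(m)$ steps. Our solvers are fixed sequences of linear operations, so their adjoints can be applied at the same cost by reversing the sequence. Thus a solver provides a black box for $S_\eta$.

\begin{proposition}\label{prop:descend}
Let $\beta=\lceil\nu^\delta\rceil$ and $\nu^{-O(1)}\leq\eta\leq2\kappa$. From a solver for $\eta$ of cost $m\geq1$, we can construct a solver for $\eta/\beta$ of cost $\lambda\big(m+\poly(\lambda\beta)\big)$. The construction takes $m\poly(\lambda\beta)$ steps.
\end{proposition}
\begin{proof}
Put $\eta'=\eta/\beta$ and $\eta''=\eta/(2\beta)$, and let $R=(\eta-\eta'')S_\eta$.

We begin by finding coordinates in which Theorem (B) applies to $R$. Lemma \ref{lem:res} gives $\|R^t\|\leq\nu(1-1/2\beta)^t$, and \eqref{eq:res} gives $S_{\eta''}=\sum_{t\geq0}R^tS_\eta$. So $O(\lambda\beta)$ calls to the solver produce Hermitian approximations $W$ of $S_{\eta''}(I)$ and $W'$ of $S_{\eta''}^*(I)$, accurate to any fixed power of $1/\nu$. The errors of the solver are amplified only polynomially here, because the powers of $R$ are bounded by $\nu$.

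Compute a Cholesky factorisation $W'=L^*L$, and diagonalise $LWL^*=UD^2U^*$. We absorb the error of this diagonalisation into $W$, so that the equation holds exactly. The matrix $g=D^{-1/2}U^*L$ then satisfies
\[
gWg^*=D\qquad\text{and}\qquad g^*Dg=W',
\]
and both $g$ and $D$ have condition number $\nu^{O(1)}$.

The matrix $(1+\eta'')W-\Phi(W)$ is close to $I$, and hence positive. Therefore $(1+\eta)W-\Phi(W)\succeq(\eta-\eta'')W$, and applying $S_\eta$ gives $R(W)\preceq W$. Likewise $R^*(W')\preceq W'$. Now conjugate all operators by $Z\mapsto gZg^*$, keeping the same names. This changes errors by a factor of at most $\nu^{O(1)}$, and in the new coordinates we have
\[
R(D)\preceq D\qquad\text{and}\qquad R^*(D)\preceq D .
\]
In particular $\|R\|\leq1$, by Lemma \ref{lem:cs}.

The operator $R'=(\eta-\eta')S_\eta$ is $R$ times a positive scalar of size at most $1-1/(2\beta)$. Theorem (B), with the solver as its black box, constructs $\widetilde R$ with $\|R'-\widetilde R\|\leq1/(16\beta)$. This takes $m\poly(\lambda\beta)$ steps, and $\widetilde R$ can be applied in $\poly(\lambda\beta)$ steps {\em without calling the solver}. We have $\|\widetilde R\|\leq1-7/(16\beta)$. So the operator $\mathcal M=\sum_{t<4\beta}\widetilde R^{\,t}$ satisfies
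\[
\|\id-\mathcal M(\id-R')\|=\|\widetilde R^{4\beta}+\mathcal M(R'-\widetilde R)\|\leq e^{-7/4}+\frac17<\frac13 .
\]
By \eqref{eq:res}, the matrix $S_{\eta'}Y$ is the solution of $X-R'X=S_\eta Y$. Hence the iteration
\[
X\longleftarrow X+\mathcal M\big(S_\eta Y-X+R'X\big),
\]
started from zero, reaches any inverse polynomial accuracy in $O(\lambda)$ rounds. Since the iteration is a contraction, this remains true when $S_\eta$ and $R'$ are evaluated by the solver at a higher polynomial accuracy. Each round costs $O(m)+\poly(\lambda\beta)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem {\rm (A)}]
For $\eta=2\kappa$, truncating the series for $S_\eta$ gives a solver of cost $\lambda$. Apply Proposition \ref{prop:descend} repeatedly until $\eta\leq1/(4\nu)$. This takes $J=O(1/\delta)$ applications. Each multiplies the previous cost by only $\lambda$, and adds $\poly(\lambda\beta)$. So the cost of the last solver, and the total cost of constructing it, are at most $\lambda^{J+1}\poly(\lambda\beta)$. This is $O(\nu^{c\delta})$ for an absolute constant $c$.

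Let $\widehat S$ be the operator applied by the last solver, with accuracy $\nu^{-3}$. Since $\id-S_\eta(\id-\Phi)=\eta S_\eta$ has norm at most $1/4$, we have $\|\id-\widehat S(\id-\Phi)\|\leq1/2$. Therefore $O(\log(\kappa/\epsilon))$ rounds of
\[
X\longleftarrow X+\widehat S\big(Y-X+\Phi(X)\big)
\]
give the required accuracy. Finally, replace $\delta$ by $\delta/(2c)$ to absorb the logarithmic factors.
\end{proof}

\section{Principal Components along Walks}\label{sec:pc}

Let $\bA_\bullet$ be a representation of a quiver with $k\geq1$ edges, with an inner product on each $\bA_v$ and total dimension $n$. Write $s(p)$ and $t(p)$ for the source and target of a walk $p$, and include the empty walk at each vertex. We call $\bA_\bullet$ {\em summable} if
\[
\kappa(\bA_\bullet)=\sum_p\|\bA_p\|_F^2
\]
is finite. Every representation becomes summable once its edge maps are multiplied by a small enough discount factor. Fix mean-centred data $y_1,\ldots,y_m$ in the total space, and let $S$ be their sample covariance, with blocks $S_{uv}$.

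\begin{definition}
The {\bf walk covariance} at a vertex $v$ of a summable representation is
\[
W_v=\sum_{t(p)=v}\bA_p\,S_{s(p)s(p)}\,\bA_p^* .
\]
Its eigenvectors, in order of decreasing eigenvalue, are the {\bf walk principal components} at $v$.
\end{definition}

The image of $W_v$ is spanned by the transported data $\bA_py_{i,s(p)}$ with $t(p)=v$. These images therefore form the smallest subrepresentation that contains the data. The first $r$ components span an $r$-dimensional subspace of $\bA_v$ with least total squared distance to the transported data, and compressing the edge maps to such subspaces gives a smaller representation. None of this requires $\bA_\bullet$ to have a nonzero section.

\begin{corollary}
Fix $\delta>0$, and let $\kappa\geq2$ be a known upper bound for $\kappa(\bA_\bullet)$. With probability at least $0.99$, all walk covariances can be computed from $S$ to accuracy $\epsilon\|S\|_F$ in $O\big(k\,n^\omega\kappa^\delta\log(1/\epsilon)\big)$ operations.
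\end{corollary}
\begin{proof}
Let $Y$ be the block diagonal part of $S$. The matrix $\sum_t\Phi^t(Y)$ is block diagonal with blocks $W_v$, and it solves \eqref{eq:main}. Both $\sum_t\Phi^t(I)$ and $\sum_t\Phi^{*t}(I)$ have trace $\kappa(\bA_\bullet)$. By Lemma \ref{lem:cs} the equation is stable, and $\Phi$ and $(\id-\Phi)^{-1}$ have norm at most $\kappa$. The empty walks show that $n\leq\kappa$, so Theorem (A) gives the result.
\end{proof}

\subsection{Examples}

\begin{example}
The last section of \cite{SHN} proposes fitting a representation to data by adding up squared errors over paths. On a quiver with cycles, a natural version sums over walks, with a discount $z>0$ small enough for convergence:
\[
\frac1m\sum_i\sum_pz^{|p|}\,\big\|y_{i,t(p)}-\bA_py_{i,s(p)}\big\|^2 .
\]
Expanding the square gives three terms. The first does not depend on the edge maps. The second is $-2\re\tr\big((I-z\sum_e\bA_e)^{-1}S\big)$, which needs one matrix inversion. The third is $\tr W$, where $W=(\id-z\Phi)^{-1}Y$ with $Y$ as above. Its gradient with respect to $\bA_e$ is $2zW'_{t(e)}\bA_eW_{s(e)}$, where $W'=(\id-z\Phi^*)^{-1}I$. So the objective and its gradient are obtained from two applications of Theorem (A).
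\end{example}

\begin{example}\label{ex:cont}
Gramians of bilinear and stochastic systems in continuous time solve $\cL(X)=-Y$, where
\[
\cL(X)=AX+XA^*+\sum_{i=1}^kN_iXN_i^*
\]
has all its eigenvalues in the open left half-plane. Scale so that $\|A\|+\sum\|N_i\|^2\leq1$, and suppose $\|\cL^{-1}\|\leq\kappa$. Put $B=(2I-A)^{-1}$, and let $\Phi$ be the completely positive operator of the family consisting of $B(2I+A)$ and the matrices $2BN_i$. Then
\[
X-\Phi(X)=-4B\cL(X)B^*.
\]
The matrix $X_0=-\cL^{-1}(I)=\int_0^\infty e^{t\cL}(I)\,dt$ is positive definite and satisfies $\Phi(X_0)\prec X_0$, so $\Phi$ has spectral radius less than one. Also $\|\Phi\|=O(1)$ and $\|(\id-\Phi)^{-1}\|=O(\kappa)$. Theorem (A) therefore solves the equation in $O\big(k\,n^\omega(n\kappa)^\delta\log(1/\epsilon)\big)$ operations.
\end{example}

\begin{example}
Let $\Phi$ be a quantum channel, that is, a completely positive operator that preserves trace. Suppose $\id-\Phi$ is invertible on traceless matrices, with inverse of norm at most $\kappa$, and let $\sigma$ be the unique fixed point of trace one. Put $\eta=1/(4\kappa)$. Lemma \ref{lem:cs} gives $\|\Phi^t\|\leq\sqrt n$, so Theorem (A), applied to $\Phi/(1+\eta)$, provides an operator $\widehat S$ within any inverse polynomial distance of $S_\eta$. On traceless matrices, $\eta S_\eta$ has norm at most $1/3$. Start from $X=I/n$, and repeatedly subtract the traceless part of $\widehat S(X-\Phi(X))$. Each round at least halves $\|X-\sigma\|_F$, so the steady state is found within the bounds of Theorem (A). The same iteration, with Example \ref{ex:cont} applied to $\cL-\eta\,\id$, finds steady states of Lindblad equations with arbitrary jump operators.
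\end{example}

\begin{remark}
These are asymptotic results in exact arithmetic. The constants are large, and we have not analysed rounding errors. The dependence on $\kappa$ is subpolynomial, and we do not know whether it can be made polylogarithmic. Our method also says nothing about multi-term matrix equations without positivity, such as those that define the morphisms between two arbitrary representations of a wild quiver.
\end{remark}

\begin{thebibliography}{JLM+23}
\footnotesize

\bibitem[AJSS19]{AJSS} A.~Ahmadinejad, A.~Jambulapati, A.~Saberi and A.~Sidford. Perron--Frobenius theory in nearly linear time: positive eigenvectors, M-matrices, graph kernels, and other applications. {\em SODA}, 2019.

\bibitem[BCL94]{BCL} K.~Ball, E.~Carlen and E.~Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. {\em Invent. Math.} 115, 1994.

\bibitem[BPP19]{BPP} B.~Balle, P.~Panangaden and D.~Precup. Singular value automata and approximate minimization. {\em Math. Structures Comput. Sci.} 29, 2019.

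\bibitem[BD11]{BD} P.~Benner and T.~Damm. Lyapunov equations, energy functionals, and model order reduction of bilinear and stochastic systems. {\em SIAM J. Control Optim.} 49, 2011.

\bibitem[BGRT26]{BGRT} G.~Beugnot, P.~Gregory, R.~Robin and A.~Tilloy. Well-conditioned iterative methods for large open quantum systems. arXiv:2608.30860, 2026.

\bibitem[Cho75]{Choi} M.-D.~Choi. Completely positive linear maps on complex matrices. {\em Linear Algebra Appl.} 10, 1975.

\bibitem[CKP+17]{CKP} M.~Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~Rao, A.~Sidford and A.~Vladu. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed graphs. {\em STOC}, 2017.

\bibitem[Dam08]{Damm} T.~Damm. Direct methods and ADI-preconditioned Krylov subspace methods for generalized Lyapunov equations. {\em Numer. Linear Algebra Appl.} 15, 2008.

\bibitem[FW56]{FW} M.~Frank and P.~Wolfe. An algorithm for quadratic programming. {\em Naval Res. Logist. Quart.} 3, 1956.

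\bibitem[FK99]{FK} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. {\em Combinatorica} 19, 1999.

\bibitem[JLM+23]{JLMSST} A.~Jambulapati, J.~Li, C.~Musco, K.~Shiragur, A.~Sidford and K.~Tian. Structured semidefinite programming for recovering structured preconditioners. {\em NeurIPS}, 2023.

\bibitem[KLP+16]{KLPSS} R.~Kyng, Y.~T.~Lee, R.~Peng, S.~Sachdeva and D.~Spielman. Sparsified Cholesky and multigrid solvers for connection Laplacians. {\em STOC}, 2016.

\bibitem[LW24]{LW} C.~Lancien and A.~Winter. Approximating quantum channels by completely positive maps with small Kraus rank. {\em Quantum} 8, 2024.

\bibitem[Moo81]{Moore} B.~Moore. Principal component analysis in linear systems: controllability, observability, and model reduction. {\em IEEE Trans. Automat. Control} 26, 1981.

\bibitem[NRV14]{NRV} A.~Naor, O.~Regev and T.~Vidick. Efficient rounding for the noncommutative Grothendieck inequality. {\em Theory Comput.} 10, 2014.

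\bibitem[PIS25]{PIS} D.~Palitta, M.~Iannacito and V.~Simoncini. A subspace-conjugate gradient method for linear matrix equations. arXiv:2501.02938, 2025.

\bibitem[Pis03]{Pis} G.~Pisier. {\em Introduction to Operator Space Theory}. Cambridge University Press, 2003.

\bibitem[SHN21]{SHN} A.~Seigal, H.~A.~Harrington and V.~Nanda. Principal components along quiver representations. arXiv:2104.10666, 2021.

\bibitem[Sim16]{Sim} V.~Simoncini. Computational methods for linear matrix equations. {\em SIAM Rev.} 58, 2016.

\bibitem[Sob25]{Sob} A.~Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. {\em ICALP}, 2025.

\bibitem[ST14]{ST} D.~Spielman and S.-H.~Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. {\em SIAM J. Matrix Anal. Appl.} 35, 2014.

\bibitem[Tro12]{Tropp} J.~Tropp. User-friendly tail bounds for sums of random matrices. {\em Found. Comput. Math.} 12, 2012.

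\bibitem[Voe23]{Voet} Y.~Voet. Preconditioning techniques for generalized Sylvester matrix equations. arXiv:2307.07884, 2023.

\end{thebibliography}

\end{document}
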